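\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{hs}}}
\DeclareMathOperator{\Ad}{Ad}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Amenability versus approximability]{Amenability versus approximability by unitary matrices}
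\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated elementary amenable group whose hyperlinear and sofic profiles are at least doubly exponential. We deduce that it cannot be approximated by unitary matrices in any symmetric norm for which the norm of the $n\times n$ identity grows at least like a certain power of $\log\log n$. This covers the Macaev norm and all Schatten $p$-norms with $p<\infty$ at once. We also give solvable examples for all norms growing at least like $(\log n)^\alpha$ with $\alpha>1/2$.
\end{abstract}

\maketitle

\section{Introduction}

An infinite group may have very few finite dimensional representations and still have many maps into unitary groups that are nearly multiplicative. Every amenable group has such maps, whether errors are measured in the operator norm or in the normalized Hilbert--Schmidt norm $\hs{a}=\tau(a^*a)^{1/2}$, where $\tau$ is the normalized trace. We study how large the matrices must be, and which other norms can be used.

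Let $E$ be a finite subset of a group $\Gamma$, and fix a norm $\|\cdot\|$ on matrices. A map $\varphi\colon E\to\U(N)$ is \emph{$\eps$-multiplicative} if
\[
\|\varphi(gh)-\varphi(g)\varphi(h)\|\leq\eps\ \text{ whenever }\ g,h,gh\in E.
\]
The \emph{hyperlinear profile} of $E$ records, as a function of $\eps$, the least $N$ for which some such map is $\eps$-multiplicative for $\hs{\cdot}$ and keeps the nontrivial elements of $E$ away from the identity. It was introduced by Slofstra and Vidick \cite{SV}, following Cornulier's \emph{sofic profile} \cite{Cornulier}, which uses permutations and the normalized Hamming distance.

Both profiles are finite for amenable groups, and lower bounds have been hard to come by. Slofstra \cite{Slofstra} found a group with hyperlinear profile at least $\exp(\eps^{-c})$ for some $c>0$. Among amenable groups, the strongest result we know is the recent construction by Douglas and Mghirbi \cite{DM} of a finitely presented elementary amenable group with nearly exponential sofic profile. To our knowledge, it was open whether either profile of an amenable group can be superexponential. Our main result shows that both can.

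\begin{theorem}\label{ThmProfile}
There are a finitely generated elementary amenable group $\Gamma$, a finite set $E\subseteq\Gamma$, a nontrivial element $z\in E$, and $c>0$ such that the following holds for all small enough $\eps>0$. If $\varphi\colon E\to\U(N)$ is $\eps$-multiplicative for $\hs{\cdot}$ and $\hs{\varphi(z)-1}\geq1$, then
\[
N\geq\exp(\exp(\eps^{-c})).
\]
\end{theorem}

For permutation matrices, $\hs{a-b}^2$ is twice the normalized Hamming distance. So the sofic profile of $E$ obeys a bound of the same form.

\subsection{Applications to approximation in symmetric norms}

A \emph{symmetric norm} $\|\cdot\|_\Phi$ is a choice of a unitarily invariant norm on each $\mathrm M_n(\C)$ which is unchanged by adding zero rows and columns, and which gives norm one to rank one projections. We write $\Phi(n)=\|1_n\|_\Phi$. Thus $\Phi(n)=1$ for the operator norm, and $\Phi(n)=n^{1/p}$ for the Schatten $p$-norm, whose case $p=2$ is the Frobenius norm. For the \emph{Macaev norm} $\sum_js_j(a)/j$, where $s_1(a)\geq s_2(a)\geq\cdots$ are the singular values, $\Phi(n)$ grows like $\log n$.

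A countable group $\Gamma$ is \emph{$\Phi$-approximable} if there are maps $\varphi_j\colon\Gamma\to\U(N_j)$ such that
\[
\lim_j\|\varphi_j(gh)-\varphi_j(g)\varphi_j(h)\|_\Phi=0\ \text{ for all }\ g,h\in\Gamma
\]
and $\liminf_j\|\varphi_j(g)-1\|_\Phi>0$ for all $g\neq1$. Groups that are not Frobenius approximable were first found by De Chiffre, Glebsky, Lubotzky, and Thom \cite{DGLT}. The other Schatten norms were treated in \cite{LO} and \cite{BDL}; see \cite{FSS} for more recent examples. The groups in these papers are not amenable. By the theorem of Tikuisis, White, and Winter \cite{TWW}, all amenable groups are approximable in the operator norm. The following questions were raised in \cite[\S1]{DGLT} and in Thom's ICM address \cite[\S3.1]{Thom}.
\begin{enumerate}
\item\label{Q1} Is every amenable, or at least every solvable, group Frobenius approximable?
\item\label{Q2} Is Frobenius approximability preserved by semidirect products with $\Z$?
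\end{enumerate}
Theorem \ref{ThmProfile} shows that the answer to Question \eqref{Q1} is negative even for norms that are very close to the operator norm.

\begin{theorem}\label{ThmNorms}
Let $\Gamma$ be the group of Theorem \ref{ThmProfile}. There is $\beta>0$ such that $\Gamma$ is not $\Phi$-approximable for any symmetric norm with
\[
\liminf_{n\to\infty}\frac{\Phi(n)}{(\log\log n)^\beta}>0.
\]
\end{theorem}

The hypothesis cannot be weakened to $\Phi(n)\to\infty$, whichever amenable group one takes (Remark \ref{RemSlow}). A simpler instance of our construction gives solvable groups, which still fail to be approximable in the Macaev norm and in all Schatten $p$-norms with $p<\infty$.

\begin{theorem}\label{ThmSolvable}
For every $\alpha>1/2$ there is a finitely generated solvable group, of derived length at most four, which is not $\Phi$-approximable for any symmetric norm with $\liminf_n\Phi(n)/(\log n)^\alpha>0$.
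\end{theorem}

Question \eqref{Q2} has a negative answer as well.

\begin{corollary}\label{CorZ}
For every $p\in[1,\infty)$ there is a semidirect product $H\rtimes\Z$ which is not approximable in the Schatten $p$-norm, although $H$ is.
\end{corollary}

Each of our obstructions uses only finitely many relations, but we do not claim that the groups themselves are finitely presented. The one deep result that we rely on is the quantum soundness of the tensor code test, due to Ji, Natarajan, Vidick, Wright, and Yuen \cite{JNVWY}. It is not needed for Theorem \ref{ThmSolvable}.

\subsection*{Outline of the paper}

In \S\ref{SecNorms}, we show that lower bounds on the dimension of Hilbert--Schmidt approximations obstruct approximation in symmetric norms. In \S\ref{SecDimension}, we describe two systems of relations whose approximate solutions have large dimension. The first comes from the code of multilinear polynomials in $k$ variables. It forces dimension $2^{2^k}$ and tolerates errors that are only polynomially small in $k$.

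The task is then to derive these relations, for every $k$ and in polynomially many steps each, from one finite set of relations that holds in an amenable group. In \S\ref{SecAbels}, we use triangular groups modelled on that of Abels \cite{Abels} to turn short computations in a ring into short derivations in a group. In \S\ref{SecGroups}, we supply the rings and prove the theorems.

\subsection*{Conventions}

The free group on $T$ is denoted by $F(T)$, and $[g,h]=ghg^{-1}h^{-1}$. Given $R\subseteq F(T)$, the \emph{area} of a word is the least number of conjugates of elements of $R^{\pm1}$ whose product is that word. If a homomorphism $\rho\colon F(T)\to\U(N)$ sends every element of $R$ within $\eps$ of $1$ in a unitarily invariant norm, then it sends every word of area $n$ within $n\eps$ of $1$. The symbol $\E$ denotes a uniform average.

\section{Dimension bounds and symmetric norms}\label{SecNorms}

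This section reduces our theorems to estimates on a single function. We fix a group $\Gamma$ with a finite generating set $T$ containing a central element $z$ of order two. We also fix a finite set $R\subseteq F(T)$ of relations of $\Gamma$ which contains $z^2$ and $[z,s]$ for all $s\in T$.

\begin{definition}
For $\eps>0$, let $N_R(\eps)$ be the infimum of those $N\geq1$ for which there is a homomorphism $\rho\colon F(T)\to\U(N)$ with
\[
\rho(z)=-1\ \text{ and }\ \hs{\rho(r)-1}\leq\eps\ \text{ for all }\ r\in R.
\]
\end{definition}

We use two facts about unitarily invariant norms. First, if $u$ is unitary, then the self-adjoint unitary $u'=\operatorname{sgn}(\operatorname{Re}u)$, with $\operatorname{sgn}0=1$, satisfies
\begin{equation}\label{EqInvolution}
\|u'-u\|\leq\|u^2-1\|,
\end{equation}
as one checks on eigenvalues. Second, a unitary factor in the polar decomposition of a matrix is a nearest unitary to that matrix \cite{FH}.

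The next lemma cuts an approximate representation by a spectral projection of $z$. This device is familiar; see \cite{SV} and \cite{BDL} for related uses of involutions.

\begin{lemma}\label{LemCut}
There is $K>0$, depending only on $R$, with the following property. Let $\|\cdot\|_\Phi$ be a symmetric norm, and let $\rho\colon F(T)\to\U(N)$ be a homomorphism with $\|\rho(r)-1\|_\Phi\leq\delta$ for all $r\in R$. Then there is a projection $P$ with $\|\rho(z)-(1-2P)\|_\Phi\leq\delta$. If $P$ has rank $n\geq1$, there is also a homomorphism $\sigma\colon F(T)\to\U(n)$ with
\[
\sigma(z)=-1\ \text{ and }\ \|\sigma(r)-1\|_\Phi\leq K\delta\ \text{ for all }\ r\in R.
\]
\end{lemma}

\begin{proof}
By \eqref{EqInvolution}, there is a self-adjoint unitary $J=1-2P$ within $\delta$ of $\rho(z)$. For $s\in T\setminus\{z\}$ we have $\|J\rho(s)J-\rho(s)\|_\Phi\leq3\delta$. Hence the matrix $(\rho(s)+J\rho(s)J)/2$, which commutes with $J$, is within $3\delta/2$ of $\rho(s)$. Take its polar decomposition in the commutant of $J$. The unitary factor $\rho'(s)$ is then within $3\delta$ of $\rho(s)$. Put $\rho'(z)=J$, and let $\sigma$ be the restriction of $\rho'$ to the range of $P$. The conclusion holds with $K=1+3\max_{r\in R}|r|$.
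\end{proof}

\begin{proposition}\label{PropCriterion}
Let $\|\cdot\|_\Phi$ be a symmetric norm, and put
\[
\theta(n)=n^{-1/4}+\Phi(\lceil\sqrt n\,\rceil)^{-1}.
\]
If there is $\delta>0$ such that $N_R(\delta\theta(n))>n$ for all $n\geq1$, then $\Gamma$ is not $\Phi$-approximable.
\end{proposition}

\begin{proof}
Let $a\in\mathrm M_n(\C)$. Since a unitarily invariant norm is monotone in the singular values, $s_j(a)\leq\|a\|_\Phi/\Phi(j)$. Treating the indices $j<\sqrt n$ and $j\geq\sqrt n$ separately gives
\begin{equation}\label{EqCompare}
\hs a\leq\theta(n)\|a\|_\Phi.
\end{equation}
Suppose that $\varphi_j\colon\Gamma\to\U(N_j)$ are asymptotically multiplicative for $\|\cdot\|_\Phi$. Extend $\varphi_j|_T$ to a homomorphism $\rho_j$ on $F(T)$. Then
\[
\delta_j=\max_{r\in R}\|\rho_j(r)-1\|_\Phi\to0.
\]
Let $n$ be the rank of the projection that Lemma \ref{LemCut} provides for $\rho_j$. If $K\delta_j\leq\delta$ and $n\geq1$, then \eqref{EqCompare} gives $N_R(\delta\theta(n))\leq n$, contrary to our assumption. So $n=0$ for all large $j$, and $\|\varphi_j(z)-1\|_\Phi\leq\delta_j\to0$.
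\end{proof}

\section{Relations that force large dimension}\label{SecDimension}

\subsection{Multilinear polynomials}

Let $q$ be a power of two and let $\psi\colon\F_q\to\F_2$ be a nonzero linear functional. Put $\chi(\lambda)=(-1)^{\psi(\lambda)}$. Let $\cP$ be the space of polynomials over $\F_q$ in $k$ variables which have degree at most one in each variable. It has $q^{2^k}$ elements. By the Schwartz--Zippel lemma, a nonzero element of $\cP$ vanishes on at most a fraction $k/q$ of $\F_q^k$. For $y\in\F_q^k$, define $f_y\in\cP$ by
\[
f_y(x)=\prod_{i=1}^k(1+x_i+y_i).
\]
We write $x^{i,0}$ and $x^{i,1}$ for the points obtained from $x$ by changing the $i$th coordinate to $0$ and to $1$, respectively.

A \emph{measurement} is a family of projections in $\mathrm M_N(\C)$ with sum $1$. We need the main theorem of \cite{JNVWY} only for the code of affine functions on $\F_q$, whose $k$th tensor power is $\cP$. We take the free integer parameter of that theorem to be $24k^3$. We also assume for all lines and all pairs what is assumed there only on average.

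\begin{theorem}[{\cite[Theorem 4.1]{JNVWY}}]\label{ThmTensor}
There are absolute constants $C,b>0$ such that the following holds. Suppose that we are given measurements
\begin{itemize}
\item $(A^x_a)_{a\in\F_q}$ for each $x\in\F_q^k$,
\item $(P^{x,x'}_{a,a'})_{a,a'\in\F_q}$ for each pair $x,x'\in\F_q^k$, and
\item $(B^\ell_g)_g$ for each axis-parallel line $\ell\subseteq\F_q^k$, indexed by the affine functions $g\colon\ell\to\F_q$.
\end{itemize}
Suppose that for all $x,x'$ and all $\ell\ni x$, each of the sums
\[
\sum_{a,a'}\tau(P^{x,x'}_{a,a'}A^x_a),\qquad\sum_{a,a'}\tau(P^{x,x'}_{a,a'}A^{x'}_{a'}),\qquad\sum_g\tau(B^\ell_gA^x_{g(x)})
\]
is at least $1-\eps$. Then there is a measurement $(G_f)_{f\in\cP}$ with
\[
\E_x\sum_f\tau(G_fA^x_{f(x)})\geq1-Ck^C(\eps^b+q^{-b}+e^{-bk}).
\]
\end{theorem}

To produce the measurements, a crude stability estimate is enough.

\begin{lemma}\label{LemRound}
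Let $H=\F_2^n$, and let $U\colon H\to\U(N)$ be $\eta$-multiplicative for $\hs\cdot$. There is a representation $V\colon H\to\U(N)$ with $\hs{V(h)-U(h)}\leq3|H|^2\eta$ for all $h\in H$.
\end{lemma}

\begin{proof}
Note that $\hs{U(0)-1}\leq\eta$. By \eqref{EqInvolution}, the images of the basis vectors are within $2\eta$ of self-adjoint unitaries $U_1,\dots,U_n$. These satisfy $\hs{U_iU_j-U_jU_i}\leq10\eta$.

We choose commuting self-adjoint unitaries $V_1,\dots,V_n$ in turn. Let $a_j$ be the average of the conjugates of $U_j$ under $\langle V_1,\dots,V_{j-1}\rangle$, and put $V_j=\operatorname{sgn}(a_j)$. As $V_j$ is a nearest unitary to $a_j$, the numbers $\delta_j=\hs{V_j-U_j}$ satisfy
\[
\delta_j\leq2\hs{a_j-U_j}\leq\sum_{i<j}\hs{V_iU_j-U_jV_i}\leq\sum_{i<j}(10\eta+2\delta_i).
\]
By induction, $\delta_j+5\eta\leq5\cdot3^{j-1}\eta$. The representation defined by the $V_j$ is therefore within $\eta+\sum_j(\delta_j+3\eta)\leq3^{n+1}\eta$ of $U$.
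\end{proof}

The next proposition is a form of the quantum low-degree test of Natarajan and Vidick \cite{NV}. The role of a spectral gap in such arguments was brought out by de la Salle \cite{dlS}. Theorem \ref{ThmTensor} was recast as a statement about group presentations by Chapman, Vidick, and Yuen \cite{CVY}.

\begin{proposition}\label{PropCode}
There are integers $C_0\geq2$ and $k_0$ such that the following holds whenever $k\geq k_0$ and $q\geq k^{C_0}$. Let $X_{\lambda,x}$ and $Z_{\lambda,x}$, for $\lambda\in\F_q$ and $x\in\F_q^k$, be elements of $\U(N)$. Suppose that every instance of the equations
\begin{align}
X_{\lambda,x}X_{\mu,x}&=X_{\lambda+\mu,x},\label{C1}\\
X_{\lambda,x}X_{\mu,y}&=X_{\mu,y}X_{\lambda,x},\label{C2}\\
X_{\lambda,x}&=X_{\lambda(1+x_i),\,x^{i,0}}\,X_{\lambda x_i,\,x^{i,1}},\label{C3}\\
[Z_{\mu,y},X_{\lambda,x}]&=\chi(\lambda\mu f_y(x))\label{C4}
\end{align}
holds up to an error of at most $q^{-5}$ in $\hs\cdot$. Then $N\geq2^{2^k}$.
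\end{proposition}

\begin{proof}
Representations $V$ of $\F_q$ correspond to measurements $(A_a)_{a\in\F_q}$ through $V(\lambda)=\sum_a\chi(\lambda a)A_a$, and similarly for $\F_q^2$. For two representations of $\F_q$, orthogonality of characters gives
\begin{equation}\label{EqFourier}
\sum_a\tau(A_aA'_a)=1-\tfrac12\E_\lambda\hs{V(\lambda)-V'(\lambda)}^2.
\end{equation}
By \eqref{C1} and \eqref{C2}, Lemma \ref{LemRound} applies to the maps
\[
\lambda\mapsto X_{\lambda,x}\ \text{ and }\ (\lambda,\lambda')\mapsto X_{\lambda,x}X_{\lambda',x'}.
\]
They are thus within $O(1/q)$ of representations $V^x$ and $V^{x,x'}$. Let $A^x$ and $P^{x,x'}$ be the corresponding measurements. For the line $\ell$ through $x$ in direction $i$, put
\[
B^\ell_g=P^{x^{i,0},\,x^{i,1}}_{g(x^{i,0}),\,g(x^{i,1})}.
\]
Since $g(x)=(1+x_i)g(x^{i,0})+x_ig(x^{i,1})$, we have
\[
\sum_g\chi(\lambda g(x))B^\ell_g=V^{x^{i,0},\,x^{i,1}}(\lambda(1+x_i),\lambda x_i).
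\]
By \eqref{C3}, this is within $O(1/q)$ of $V^x(\lambda)$. Likewise, $V^{x,x'}(\lambda,0)$ and $V^{x,x'}(0,\lambda)$ are within $O(1/q)$ of $V^x(\lambda)$ and $V^{x'}(\lambda)$. By \eqref{EqFourier}, Theorem \ref{ThmTensor} applies with $\eps=O(q^{-2})$.

Choose $C_0\geq2$ with $bC_0>C$. Below, $o(1)$ denotes a quantity that tends to zero as $k\to\infty$, uniformly in all other data. Let $(G_f)_f$ be given by Theorem \ref{ThmTensor}, and put $W_{\lambda,x}=\sum_f\chi(\lambda f(x))G_f$. By \eqref{EqFourier},
\[
\E_{\lambda,x}\hs{W_{\lambda,x}-X_{\lambda,x}}^2=o(1).
\]
Fix $\mu$ and $y$, and write $Z=Z_{\mu,y}$ and $h=\mu f_y$. Define a unit vector $\xi\in\ell_2(\cP)$ by $\xi(f)=\tau(G_f)^{1/2}$. From \eqref{C4} we obtain
\begin{align*}
1-o(1)&\leq\E_{\lambda,x}\,\chi(\lambda h(x))\,\tau(ZW_{\lambda,x}Z^*W_{\lambda,x})\\
&=\sum_{f,f'}\Pr_x[(f+f'+h)(x)=0]\;\tau(ZG_fZ^*G_{f'})\\
&\leq\frac kq+\sum_f\xi(f)\xi(f+h).
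\end{align*}
In the last step we used that the traces are nonnegative with sum $1$, and applied the Cauchy--Schwarz inequality to those with $f'=f+h$. Hence $\langle\Theta\xi,\xi\rangle\geq1-o(1)$, where $\Theta$ is the average over $\mu$ and $y$ of translation by $\mu f_y$.

The characters of $\cP$ have the form $\chi\circ\Lambda$ with $\Lambda\colon\cP\to\F_q$ linear over $\F_q$. The corresponding eigenvalue of $\Theta$ is $\Pr_y[\Lambda(f_y)=0]$. Now
\[
\Lambda(f_y)=\sum_{I\subseteq\{1,\dots,k\}}\Lambda\Big(\prod_{i\in I}x_i\Big)\prod_{i\notin I}(1+y_i)
\]
is a nonzero multilinear polynomial in $y$ if $\Lambda\neq0$. So the eigenvalues at nontrivial characters are at most $k/q$. At most $N$ of the projections $G_f$ are nonzero, so the component of $\xi$ along the constants has squared norm at most $N/|\cP|$. Therefore $1-o(1)\leq N/|\cP|+k/q$. For large $k$, this gives $N\geq q^{2^k}/2\geq2^{2^k}$.
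\end{proof}

\subsection{Pairwise relations}

For the solvable examples we use a weaker bound with an elementary proof. It concerns a variant of the overlapping qubits of \cite{CRSV}. The proof combines a union bound for projections, as in \cite{Gao}, with a bound for random access codes, as in \cite{Nayak}. We obtain the latter by the method of \cite{AW}.

\begin{proposition}\label{PropPairs}
Let $n\eta^2\leq1/9$, and let $X_1,\dots,X_n,Z_1,\dots,Z_n\in\U(N)$ satisfy
\[
\hs{X_i^2-1}\leq\eta\ \text{ and }\ \hs{[Z_j,X_i]-(-1)^{\delta_{ij}}}\leq\eta\ \text{ for all }\ i,j.
\]
Then $N\geq e^{n/16}$.
\end{proposition}

\begin{proof}
By \eqref{EqInvolution}, we may assume that $X_i^2=1$ and that the second estimate holds with $3\eta$. We work in the Hilbert space $(\mathrm M_N(\C),\hs\cdot)$. Fix $j$, and consider the orthogonal projections $\Pi_i=(1+(-1)^{\delta_{ij}}\Ad X_i)/2$. Each of them moves $Z_j$ by at most $3\eta/2$. Any orthogonal projection $\Pi$ satisfies $\|\xi-\Pi\zeta\|^2\leq\|\xi-\Pi\xi\|^2+\|\xi-\zeta\|^2$, so
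\[
\hs{Z_j-\Pi_1\cdots\Pi_nZ_j}^2\leq9n\eta^2/4\leq1/4.
\]
For $s\in\{0,1\}^n$, let $U_s=X_1^{s_1}\cdots X_n^{s_n}$. Then $\Pi_1\cdots\Pi_nZ_j=\E_s(-1)^{s_j}U_sZ_jU_s^*$. Taking the inner product with $Z_j$ gives
\[
\E_s(-1)^{s_j}\langle A_jU_s,U_s\rangle\geq1/2,\ \text{ where }\ A_j=(\Ad Z_j+\Ad Z_j^*)/2.
\]
So the largest eigenvalue of $H_s=\sum_j(-1)^{s_j}A_j$ has mean at least $n/2$. The $A_j$ are self-adjoint contractions on a space of dimension $N^2$. Jensen's inequality and $n$ applications of the Golden--Thompson inequality now give
\[
e^{n/4}\leq\E_s\operatorname{Tr}e^{H_s/2}\leq N^2\cosh(1/2)^n\leq N^2e^{n/8}.\qedhere
\]
\end{proof}

\section{Groups of Abels type}\label{SecAbels}

In this section we attach a group to a module with a distinguished vector and functional. We show that identities in the module with short proofs become group relations of small area.

Let $S$ be a finite set, and let $\pi$ be a linear representation of $F(S)$ on an $\F_2$-vector space $M$. Let $D$ be its image. Fix $v\in M$ and $w\in M^*$ with $w(v)=1$. Extend $\pi$ to the group algebra $\cA=\F_2[F(S)]$, whose elements we also view as finite sets of words. The \emph{size} of $\alpha\in\cA$ is $\sum_{g\in\alpha}(1+|g|)$. Fix finite sets $R_0,R_v,R_w\subseteq\cA$ whose elements $r$ satisfy, respectively,
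\[
\pi(r)=0,\qquad\pi(r)v=0,\qquad w\circ\pi(r)=0.
\]

\begin{definition}\label{DefCost}
We write $\alpha\equiv\beta$ if $\alpha+\beta$ is a sum of terms $grh$ with $r\in R_0$ and $g,h\in F(S)$. We write $\alpha\approx\beta$ if we also allow terms $gr$ with $r\in R_v$ and terms $rh$ with $r\in R_w$. In either case, the \emph{cost} is the least possible sum of the numbers $1+|g|+|h|$ over the terms used, where an absent word has length zero.
\end{definition}

Consider block matrices on $\F_2\oplus M\oplus M\oplus\F_2$, with the summands numbered $0,1,2,3$. For $s\in S$ and $i\in\{1,2\}$, let $s_i$ act as $\pi(s)$ on summand $i$ and trivially on the others. For $i<j$, let $u_{ij}$ be the matrix obtained from
\[
\begin{pmatrix}1&w&w&1\\0&1&1&v\\0&0&1&v\\0&0&0&1\end{pmatrix}
\]
by erasing all entries above the diagonal except the one in position $(i,j)$. Put $z=u_{03}$. Let $T$ be the set of symbols $s_i$ and $u_{ij}$, and let $\Gamma(\pi,v,w)$ be the group generated by these matrices.

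The unitriangular matrices in $\Gamma(\pi,v,w)$ form a normal torsion subgroup of nilpotency class at most three. This subgroup is therefore locally finite and metabelian, and the quotient by it is $D\times D$.

For $g\in F(S)$, let $g_i\in F(T)$ be the same word in the letters $s_i$, and put
\[
X(g)=g_1u_{13}g_1^{-1},\qquad Y(g)=g_1u_{12}g_1^{-1},\qquad Z(g)=g_1^{-1}u_{01}g_1.
\]
For $\alpha\in\cA$, put $X(\alpha)=\prod_{g\in\alpha}X(g)$, using a fixed ordering of $F(S)$. Define $Y(\alpha)$ and $Z(\alpha)$ in the same way. Let $R\subseteq F(T)$ express the following finitely many relations, all of which hold in $\Gamma(\pi,v,w)$.
\begin{enumerate}
\item[(R1)] For $s,s'\in S$: the letter $s_1$ commutes with $s'_2$, $u_{02}$, and $u_{23}$; the letter $s_2$ commutes with $u_{01}$ and $u_{13}$; and $s_1s_2$ commutes with $u_{12}$.
\item[(R2)] The letter $u_{13}$ commutes with $u_{12}$, $u_{23}$, and $u_{02}$; the letter $u_{01}$ commutes with $u_{02}$ and $u_{23}$; and $z$ commutes with every letter.
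\item[(R3)] $[u_{12},u_{23}]=u_{13}$, $[u_{01},u_{12}]=u_{02}$, $[u_{02},u_{23}]=z$, and $u_{13}^2=z^2=1$.
\item[(R4)] $Y(r)=1$ for $r\in R_0$, $X(r)=1$ for $r\in R_v$, and $Z(r)=1$ for $r\in R_w$.
\end{enumerate}

\begin{proposition}\label{PropArea}
There are an absolute constant $\kappa$ and a constant $K$, depending on the data above, such that the following holds. If $\alpha,\beta\in\cA$ have size at most $n$, then each of these relations has area at most $Kn^\kappa$ with respect to $R$.
\begin{enumerate}
\item\label{A1} $X(\alpha)X(\beta)=X(\alpha+\beta)$.
\item\label{A2} $X(\alpha)=X(\beta)$, provided that $\alpha\equiv\beta$ at cost at most $n$.
\item\label{A3} $[Z(\beta),X(\alpha)]=z^\iota$, provided that $\iota\in\{0,1\}$ and $\beta\alpha\approx\iota$ at cost at most $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
All words from $F(S)$ in this proof have length $O(n)$. We write $U\sim V$ if the area of $UV^{-1}$ is bounded by a polynomial in $n$ of absolutely bounded degree. Put
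\[
X'(g)=g_2u_{23}g_2^{-1},\qquad Z'(g)=g_2^{-1}u_{02}g_2,\qquad C(g)=[Z'(g),u_{23}].
\]
After $O(n^2)$ uses of (R1), conjugation by $g_1h_2$ sends the letters $u_{13}$, $u_{23}$, $u_{12}$, $u_{01}$, $u_{02}$ to
\[
X(g),\quad X'(h),\quad Y(gh^{-1}),\quad Z(g^{-1}),\quad Z'(h^{-1}),
\]
respectively. Conjugating (R2) shows that, up to $\sim$ and for all $g$ and $h$, the word $X(g)$ commutes with $Y(h)$, $X'(h)$, and $Z'(h)$, while $Z(g)$ commutes with $X'(h)$ and $Z'(h)$. Conjugating (R3) gives
\begin{equation}\label{EqSteinberg}
[Y(g),X'(h)]\sim X(gh),\qquad[u_{01},Y(g)]\sim Z'(g),\qquad X(g)^2\sim1.
\end{equation}
In particular, $X(g)$ commutes with $X(h)\sim[Y(h),u_{23}]$. Part \eqref{A1} follows by reordering and cancelling factors.

For $r\in R_0$, expanding the commutator and using (R4) gives
\[
X(rh)\sim[Y(r),X'(h)]\sim1.
\]
Conjugating by $g_1$, we get $X(grh)\sim1$. With \eqref{A1}, this proves \eqref{A2}. Conjugating (R4) also gives $X(gr)\sim1$ for $r\in R_v$.

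We turn to \eqref{A3}. The word $C(g)$ commutes with $X(h)$, $Z(h)$, and $h_1$, because $Z'(g)$ and $u_{23}$ do. Conjugate the relation $Y(g)u_{23}Y(g)^{-1}\sim X(g)u_{23}$ by $u_{01}$. By \eqref{EqSteinberg}, the left side becomes
\[
Z'(g)X(g)u_{23}Z'(g)^{-1}\sim C(g)X(g)u_{23}.
\]
The right side becomes $u_{01}X(g)u_{01}^{-1}u_{23}$. Hence $[u_{01},X(g)]\sim C(g)$. Replacing $g$ by $hg$ and conjugating by $h_1^{-1}$, we obtain
\[
[Z(h),X(g)]\sim C(hg).
\]
It follows that, up to $\sim$, the words $C(g)$ commute with one another and satisfy $C(g)^2\sim[u_{01},X(g)^2]\sim1$. So $C$ extends additively to $\cA$, as $X$ did. Expanding commutators now gives
\[
[Z(\beta),X(\alpha)]\sim C(\beta\alpha).
\]
If $\gamma=grh$ with $r\in R_0$, or $\gamma=gr$ with $r\in R_v$, then $C(\gamma)\sim[u_{01},X(\gamma)]\sim1$. If $r\in R_w$, then $C(rh)\sim[Z(r),X(h)]\sim1$. Since $C$ is additive and $C(1)\sim z$, we conclude that $C(\beta\alpha)\sim z^\iota$.
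\end{proof}

\section{Amenable groups with large profile}\label{SecGroups}

\subsection{The module}

We now construct the data for Theorem \ref{ThmProfile}. The module is a tensor product of two factors. The first contains every finite field of characteristic two as an algebra of matrices. The second has one two-dimensional tensor factor for each variable of a multilinear polynomial.

Let $\Omega=\Z[1/2]$, and let $Q$ be the group generated by the following permutations of $\Omega$:
\[
t(\omega)=\omega+1,\qquad a(\omega)=2\omega,\qquad
b(\omega)=\begin{cases}\omega+2,&\omega\in1+2\Z,\\\omega,&\text{otherwise.}\end{cases}
\]
Write $b'$ for the word $t^{-3}bt$. The permutations $a$, $b$, and $b'$ fix $0$, and
\begin{equation}\label{EqQ}
at=t^2a,\qquad bt^2=t^2b.
\end{equation}
The group $Q$ serves to move the pair $(0,1)$ to the pair $(0,n)$ with a short proof.

\begin{lemma}\label{LemMove}
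For each $n\geq1$ there are words $g_n,h_n$ of length $O(n)$ in $a,b,b'$ such that $g_nt=t^nh_n$ has area $O(n^2)$ with respect to \eqref{EqQ}.
\end{lemma}

\begin{proof}
Write $n=2^j(2l+1)$. The second relation gives
\[
b^lt=t^{2l}(t^{-2}b)^lt=t^{2l+1}(b')^l
\]
in $O(l^2)$ steps. The first gives $a^jt^{2l+1}=t^na^j$ in $O(n)$ steps. Take $g_n=a^jb^l$ and $h_n=a^j(b')^l$.
\end{proof}

Let $M'$ be the $\F_2$-vector space with basis $(\delta_\omega)_{\omega\in\Omega}$, and let $e_{ij}$ be the matrix unit sending $\delta_j$ to $\delta_i$. Let $M''$ be the $\F_2$-vector space whose basis is the set of finite subsets of $\Omega$. The group $Q$ acts on both spaces. We write $t,a,b$ for its generators acting on $M'$, and $\bar t,\bar a,\bar b$ for its generators acting on $M''$.

Define an operator $L$ on $M''$ by $LI=I\cup\{0\}$ if $0\notin I$, and $LI=0$ otherwise. Let $L^{\mathsf T}$ be its transpose. Then $P=L^{\mathsf T}L$ is the projection onto the span of the sets that omit $0$.

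Put $M=M'\otimes M''$. Let $S$ consist of thirteen letters, acting on $M$ as the following invertible operators:
\begin{itemize}
\item $t,\ a,\ b,\ 1+e_{01},\ 1+e_{10}$ on the first factor (these letters form $S'$);
\item $\bar t,\ \bar a,\ \bar b,\ 1+L,\ 1+L^{\mathsf T}$ on the second factor (these letters form $S''$);
\item $\gamma_{ij}=1+e_{ij}\otimes L$ for $ij\in\{00,01,10\}$.
\end{itemize}
Let $v=\delta_0\otimes\emptyset$. Let $w(\delta_\omega\otimes I)$ be $1$ if $\omega=0$ and $0$ otherwise. We define
\[
\Gamma=\Gamma(\pi,v,w).
\]

\begin{lemma}\label{LemAmenable}
The group $\Gamma$ has a finite subnormal series whose factors are locally virtually abelian. In particular, it is elementary amenable.
\end{lemma}

\begin{proof}
For $j\geq1$, let $Q_j$ be the group of permutations of $\Omega$ that commute with $t^{2^j}$ and agree, outside $2^{-j}\Z$, with translation by an element of $2^{-j}\Z$. It embeds in $\Z\times(\Z^{4^j}\rtimes\operatorname{Sym}(4^j))$, so it is virtually abelian. The increasing union $\bigcup_jQ_j$ contains $t$ and $b$ and is normalized by $a$. So $Q$ has a series of the required kind.

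Consider the tensor product of two algebras: the one spanned by $1$ and the matrix units on $M'$, and the one generated by the $Q$-conjugates of $L$ and $L^{\mathsf T}$ on $M''$. It is a directed union of finite algebras, it is normalized by $Q\times Q$, and it contains the seven generators of $D$ that do not come from $Q\times Q$. Hence $D$ is an extension of a quotient of $Q\times Q$ by a locally finite normal subgroup. Finally, $\Gamma$ maps onto $D\times D$ with locally finite kernel.
\end{proof}

Choose $e\in\F_2[F(S')]$ representing $e_{00}=e_{01}e_{10}$. Choose elements of $\F_2[F(S'')]$ representing $L$ and $P$, and denote them by the same letters. From now on, we work with the following elements of $\cA$:
\[
e_{ij}=t^iet^{-j},\qquad L_i=\bar t^{\,i}L\bar t^{\,-i},\qquad P_i=\bar t^{\,i}P\bar t^{\,-i}.
\]
Let $R_0$ express the identities below, each of which holds on $M$.
\begin{enumerate}
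\item[(a)] Letters of $S'$ commute with letters of $S''$. The relations \eqref{EqQ} hold with and without bars.
\item[(b)] $e^2=e$, $ete=et^{-1}e=0$, and $he=eh=e$ for $h\in\{a,b,b'\}$.
\item[(c)] $L^2=0$, and each of $L,P$ commutes with each of $\bar a,\bar b,\bar b',L_1,P_1$.
\item[(d)] $\gamma_{ij}=1+e_{ij}L$ for $ij\in\{00,01,10\}$.
\end{enumerate}
Put
\[
R_v=\{\bar t+1,\ e+1,\ P+1\}\ \text{ and }\ R_w=\{\bar t+1,\ e+1,\ L+P\}.
\]
These sets annihilate $v$ and $w$, respectively. Let $R$ be the resulting finite set of relations of $\Gamma$ from \S\ref{SecAbels}.

\subsection{Deriving the code}

Let $q=2^m\geq k$. Choose a basis of $\F_q$ over $\F_2$, indexed by $0,\dots,m-1$, whose initial vector is $1$. Let $(\lambda_{ij})$ be the matrix of multiplication by $\lambda\in\F_q$, and put
\[
\psi(\lambda)=\lambda_{00}\ \text{ and }\ \widehat\lambda=\sum_{0\leq i,j<m}\lambda_{ij}e_{ij}\in\cA.
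\]
Both maps are additive in $\lambda$, and $\psi(1)=1$.

\begin{lemma}\label{LemRing}
There are elements $\xi(\lambda,x)\in\cA$, for $\lambda\in\F_q$ and $x\in\F_q^k$, which are additive in $\lambda$ and satisfy
\begin{align}
\xi(\lambda,x)&\equiv\xi(\lambda(1+x_i),x^{i,0})+\xi(\lambda x_i,x^{i,1}),\label{EqLine}\\
\xi(\mu,y)\xi(\lambda,x)&\approx\psi(\lambda\mu f_y(x)).\label{EqPairing}
\end{align}
All sizes and costs are bounded by a polynomial in $q$ that does not depend on $k$ or on the other parameters.
\end{lemma}

\begin{proof}
In this proof, $\equiv$ and $\approx$ always mean that the cost has such a bound, and commutation is understood up to $\equiv$. Each identity will be proved by a chain of polynomially many steps. Each step is an identity established earlier, multiplied by elements of polynomial size. Sizes stay polynomial because, in every product that we form, all but a bounded number of the factors are single words.

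\begin{claim}\label{ClaimBasic}
We have $\widehat\lambda\,\widehat\mu\equiv\widehat{\lambda\mu}$. For $1\leq i\leq k$, we have $L_i^2\equiv0$, and each of $L_i,P_i$ commutes with $\widehat\lambda$ and with $L_j,P_j$ for all $j\neq i$ in $\{1,\dots,k\}$.
\end{claim}

\begin{proof}
For $1\leq n\leq q$, Lemma \ref{LemMove} and (b) give
\[
et^ne\equiv et^nh_ne\equiv eg_nte\equiv ete\equiv0.
\]
Taking inverses of the words gives $et^{-n}e\equiv0$ in the same way. Hence the elements $e_{ij}$ with $0\leq i,j<m$ multiply as matrix units, which proves the first assertion.

By Lemma \ref{LemMove} and (c), conjugation by $\bar g_n$ fixes $L$ and $P$ and sends $L_1,P_1$ to $L_n,P_n$, up to $\equiv$. So $L$ and $P$ commute with $L_n$ and $P_n$. The remaining assertions follow by conjugating with powers of $\bar t$ and by using (a).
\end{proof}

\begin{claim}\label{ClaimGate}
For $1\leq i\leq k$ and $\lambda\in\F_q$, there is a word $\gamma_i(\lambda)\in F(S)$ of polynomial length with $\gamma_i(\lambda)\equiv1+\widehat\lambda L_i$.
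\end{claim}

\begin{proof}
Conjugation by $t^j$ sends $e_{00}$ to $e_{jj}$. For $0\leq j<l<m$, Lemma \ref{LemMove} and (b) show that conjugation by $t^jg_{l-j}$ sends $e_{01}$ and $e_{10}$ to $e_{jl}$ and $e_{lj}$, up to $\equiv$. So by (a) and (d), for all $0\leq j,l<m$ some conjugate of $\gamma_{00}$, $\gamma_{01}$, or $\gamma_{10}$ is $\equiv1+e_{jl}L_i$.

Let $\gamma_i(\lambda)$ be the product of these words over the pairs $(j,l)$ with $\lambda_{jl}=1$. If $\alpha$ is a sum of at most $m^2$ matrix units, then
\[
(1+\alpha L_i)(1+e_{jl}L_i)\equiv1+(\alpha+e_{jl})L_i.
\]
The claim follows by absorbing the factors one at a time from the left, keeping the factors not yet absorbed as a word.
\end{proof}

By the two claims, $\gamma_i(\lambda)$ commutes with every $\widehat\mu$, with every $\gamma_j(\mu)$, and with $P_j$ for $j\neq i$. Moreover, $\gamma_i(\lambda)\gamma_i(\mu)\equiv\gamma_i(\lambda+\mu)$. Define
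\[
\xi(\lambda,x)=\widehat\lambda\,\gamma_1(x_1)\cdots\gamma_k(x_k).
\]
This is additive in $\lambda$ and has polynomial size. Fix $i$, and let $\gamma'$ be the word $\prod_{j\neq i}\gamma_j(x_j)$. Moving $\gamma_i(x_i)$ to the left, and expanding that factor only, gives
\begin{equation}\label{EqExpand}
\xi(\lambda,x)\equiv\widehat\lambda\,\gamma'+L_i\,\widehat{\lambda x_i}\,\gamma'.
\end{equation}
The word $\gamma'$ is the same for $x$, $x^{i,0}$, and $x^{i,1}$. Applying \eqref{EqExpand} to all three terms proves \eqref{EqLine}.

We next prove \eqref{EqPairing}. Let $\alpha\in\cA$ have polynomial size. The elements of $R_w$ allow us to insert or delete powers of $\bar t$ on the far left, and to replace $L$ by $P$ there. The elements of $R_v$ allow us to delete $P$ and powers of $\bar t$ on the far right. Thus
\[
L_i\alpha\approx P_i\alpha\ \text{ and }\ \alpha P_i\approx\alpha.
\]
Let $\gamma_{>i}=\gamma_{i+1}(x_{i+1})\cdots\gamma_k(x_k)$, a word which commutes with $P_i$. For each $\nu\in\F_q$, we get
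\begin{align*}
\widehat\nu\,\gamma_i(x_i)\gamma_{>i}
&\equiv\widehat\nu\,\gamma_{>i}+L_i\,\widehat{\nu x_i}\,\gamma_{>i}\\
&\approx\widehat\nu\,\gamma_{>i}+\widehat{\nu x_i}\,\gamma_{>i}P_i\\
&\approx\widehat{\nu'}\,\gamma_{>i},\qquad\text{where }\nu'=\nu(1+x_i).
\end{align*}
Doing this for $i=1,\dots,k$ gives $\xi(\lambda,x)\approx\widehat\nu$ with $\nu=\lambda\prod_i(1+x_i)$. Furthermore,
\[
\widehat\nu\approx e\,\widehat\nu\,e\equiv\psi(\nu)e\approx\psi(\nu).
\]
Finally, $O(k^2)$ commutations and $k+1$ multiplications give $\xi(\mu,y)\xi(\lambda,x)\equiv\xi(\lambda\mu,x+y)$. This proves \eqref{EqPairing}.
\end{proof}

\begin{theorem}\label{ThmMain}
There is $c_0>0$ such that $N_R(\eps)\geq\exp(\exp(\eps^{-c_0}))$ for all small enough $\eps>0$.
\end{theorem}

\begin{proof}
Let $\rho\colon F(T)\to\U(N)$ be as in the definition of $N_R(\eps)$. Given $k\geq k_0$, choose a power of two $q\in[k^{C_0},2k^{C_0})$, and put
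\[
X_{\lambda,x}=\rho(X(\xi(\lambda,x)))\ \text{ and }\ Z_{\lambda,x}=\rho(Z(\xi(\lambda,x))).
\]
We apply Proposition \ref{PropArea} to the identities of Lemma \ref{LemRing}. Part \eqref{A1} gives \eqref{C1} and \eqref{C2}. Parts \eqref{A1} and \eqref{A2} give \eqref{C3}. Part \eqref{A3} gives \eqref{C4}, since $\rho(z)=-1$. In every instance the error is at most $Kq^{\kappa'}\eps$, for fixed constants $K$ and $\kappa'$.

If $c_0>0$ is small enough and $k=\lfloor\eps^{-2c_0}\rfloor$, then $k\geq k_0$ and $Kq^{\kappa'}\eps\leq q^{-5}$ for all small $\eps$. Proposition \ref{PropCode} then gives $N\geq2^{2^k}$, which exceeds $\exp(\exp(\eps^{-c_0}))$ for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmProfile}]
The group $\Gamma$ is elementary amenable by Lemma \ref{LemAmenable}. Let $E\subseteq\Gamma$ consist of the identity, the generators and their inverses, and the images of the initial segments of the words in $R$. Given $\varphi$ as in the statement, extend its values on the generators to a homomorphism $\rho$ on $F(T)$. Then $\hs{\rho(r)-1}=O(\eps)$ for $r\in R$.

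Apply Lemma \ref{LemCut} with the Frobenius norm. Since $\hs{\rho(z)-1}\geq1$, the resulting projection has rank $n\geq N/16$ when $\eps$ is small. The homomorphism $\sigma$ therefore satisfies $\hs{\sigma(r)-1}=O(\eps)$ in $\mathrm M_n(\C)$ for all $r\in R$. So $N\geq n\geq N_R(K\eps)$ for a constant $K$. By Theorem \ref{ThmMain}, we may take $c=c_0/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmNorms}]
Put $\beta=1/c_0$. The hypothesis on $\Phi$ implies that
\[
\theta(n)\leq K(\log\log(n+16))^{-\beta}
\]
for some $K$ and all $n\geq1$. For small enough $\delta>0$, Theorem \ref{ThmMain} then gives $N_R(\delta\theta(n))\geq n+16$ for all $n\geq1$. Proposition \ref{PropCriterion} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorZ}]
Let $\mathcal C$ be the class of countable groups that are approximable in the Schatten $p$-norm. Taking the direct sum of $j$ copies of a map multiplies all distances by $j^{1/p}$. So a group lies in $\mathcal C$ exactly when, for every $\eps>0$, each of its finite subsets has an $\eps$-multiplicative map that keeps nontrivial elements at distance at least $1$ from the identity. It follows that $\mathcal C$ is closed under directed unions. The usual formula for an induced representation shows that it is also closed under extensions with finite quotient.

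Suppose that $\mathcal C$ were closed under semidirect products with $\Z$. Extensions with quotient $\Z$ split, so $\mathcal C$ would be closed under extensions with finitely generated virtually abelian quotient. By taking directed unions, the same would hold for locally virtually abelian quotients. Lemma \ref{LemAmenable} would then give $\Gamma\in\mathcal C$, contradicting Theorem \ref{ThmNorms}.
\end{proof}

\begin{remark}\label{RemSlow}
There is a symmetric norm with $\Phi(n)\to\infty$ for which all countable amenable groups are approximable. To see this, list as $E_1,E_2,\dots$ the partial multiplication tables of finite subsets of amenable groups. By \cite{TWW}, each $E_i$ has a map into some $\U(N_{ij})$ which, in the operator norm, is $j^{-2}$-multiplicative and keeps nontrivial elements at distance at least $1$ from the identity. Choose weights $1=c_1\geq c_2\geq\cdots>0$ with divergent sum such that $\sum_{l\leq N_{ij}}c_l\leq j+1$ whenever $i\leq j$. For the norm $\sum_lc_ls_l(\cdot)$, these maps are $(2/j)$-multiplicative when $i\leq j$, and they remain separating.
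\end{remark}

\subsection{Solvable examples}

We finish by applying \S\ref{SecAbels} to a module over a metabelian group.

\begin{proof}[Proof of Theorem \ref{ThmSolvable}]
Fix $d\in\N$. Let $M$ be the space of finitely supported functions $\Z^d\to\F_4$, regarded as a vector space over $\F_2$. Let $v$ be the indicator function of $0$. Let $w$ be evaluation at $0$ followed by a functional $\F_4\to\F_2$ that sends $1$ to $1$.

The set $S$ consists of the coordinate shifts $t_1,\dots,t_d$ and of letters $\omega_j^\pm$ for $1\leq j\leq d$. The letter $\omega_j^\pm$ multiplies a function by a primitive cube root of unity on the half-space $\{n\in\Z^d\mid\pm n_j>0\}$, and leaves it unchanged elsewhere. The group $D$ is metabelian, so $\Gamma(\pi,v,w)$ has derived length at most four.

The element $P_j^\pm=\omega_j^\pm+(\omega_j^\pm)^2$ acts as the projection onto the corresponding half-space. We put in $R_0$ the identities saying that the shifts commute with one another, and that $t_i$ commutes with $P_j^\pm$ for $i\neq j$. For each of the pairs $(t,P)=(t_j^{\pm1},P_j^\pm)$, we also put
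\[
tP+PtP\in R_0,\qquad t+Pt\in R_v,\qquad P\in R_w.
\]
Let $R$ be the resulting set of group relations.

Fix such a pair $(t,P)$, and let $r_n=t^nP+Pt^nP$. In $\cA$ we have
\[
r_{i+j}=t^ir_j+r_it^jP+Pt^ir_j.
\]
Splitting $n$ into two nearly equal parts repeatedly, we can write $r_n$ as a sum of at most $5^{\lceil\log_2n\rceil}$ terms $gr_1h$ with $|g|+|h|=O(n)$. So $r_n\equiv0$ at cost $O(n^4)$. If $g$ is a word in the other $d-1$ shifts and $n\geq2$, then
\[
gt^n\approx gt^{n-1}Pt\equiv Pgt^{n-1}Pt\approx0.
\]
For $n=1$, we have $gt\approx gPt\equiv Pgt\approx0$.

For $i\in\{1,\dots,\ell\}^d$, let $g(i)=t_1^{i_1}\cdots t_d^{i_d}$. After reordering letters, the last paragraph gives $g(j)^{-1}g(i)\approx\delta_{ij}$ at a cost that is polynomial in $\ell$, of degree independent of $d$. By Proposition \ref{PropArea}, the relations
\[
X(g(i))^2=1\ \text{ and }\ [Z(g(j)^{-1}),X(g(i))]=z^{\delta_{ij}}
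\]
have area at most $K_d\ell^{\kappa''}$, where $\kappa''$ does not depend on $d$. Proposition \ref{PropPairs} therefore gives
\[
N_R(\eps)\geq\exp(\ell^d/16)\ \text{ whenever }\ \ell^d(K_d\ell^{\kappa''}\eps)^2\leq1/9.
\]
Since $\alpha>1/2$, we can choose $d$ with $2d/(d+2\kappa'')>1/\alpha$. Taking $\ell$ as large as allowed, we obtain $N_R(\eps)\geq\exp(\eps^{-1/\alpha})$ for all small $\eps$.

The hypothesis on $\Phi$ gives $\theta(n)\leq K(\log(n+2))^{-\alpha}$ for some $K$ and all $n\geq1$. Hence, for small enough $\delta>0$, we have $N_R(\delta\theta(n))\geq n+2$ for all $n\geq1$. Proposition \ref{PropCriterion} completes the proof.
\end{proof}

\end{document}
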